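# Rémond's conjecture for $\mathbb Q(2^{1/2},2^{1/3},2^{1/4},\dots)$ and for sums of radicals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonzero element of $\mathbb Q(2^{1/2},2^{1/3},2^{1/4},\dots)$ other than the numbers $\pm2^q$, $q\in\mathbb Q$, has Weil height at least $(\log 2)/72$. More generally, we prove the degree one form of Rémond's generalized Lehmer conjecture for all groups of finite rank that are cyclic at almost all primes. This includes every group of rank one with finite torsion. For arbitrary groups of finite rank we prove it for the ring generated by the division group, and for sums of boundedly many radicals. The last result settles a conjecture of Plessis.

## 1. Introduction

Let $h$ be the absolute logarithmic Weil height and $\mu$ the group of all roots of unity. For a subgroup $\Gamma\subset\overline{\mathbb Q}^\times$, let $\Gamma^{\rm div}$ be the group of all $\gamma$ with $\gamma^n\in\Gamma$ for some $n\ge1$. If $n$ is restricted to products of primes from a set $S$, we write $\Gamma^{S\text{-div}}$. The following is the degree one form of Rémond's generalization of Lehmer's conjecture [Ré, Conjecture 3.4], as stated in [CDPT, Conjecture 0.1].

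**Conjecture (Rémond).** *Let $K$ be a number field and $\Gamma\subset\overline{\mathbb Q}^\times$ a group of finite rank. There is $c>0$ such that $h(\alpha)\ge c$ for all $\alpha\in K(\Gamma)^\times\setminus\Gamma^{\rm div}$.*

### Previous results

- Rank zero is due to Amoroso–Dvornicich [AD] and Amoroso–Zannier [AZ1].
- Amoroso [Am] proved the first cases of positive rank, such as $K=\mathbb Q$, $\Gamma=\langle2\rangle^{\{3\}\text{-div}}$. Plessis [Pl1] extended them.
- The strongest result so far is due to Conti, Del Corso, Plessis and Terracini [CDPT, Corollary 0.7]. It covers $\Gamma=\mu\,\Gamma_0^{S\text{-div}}$ with $\Gamma_0$ finitely generated and $S$ **finite**. It requires that, for all but at most one $p\in S$, the group $\Gamma_0$ consist of units at some place above $p$. The authors point out that $\Gamma_0=\langle p,q\rangle$, $S=\{p,q\}$ is left open.
- Plessis [Pl2, §1.2] stated as a separate conjecture the case of sums of boundedly many radicals, under an additional equidistribution hypothesis. He proved it when all conjugates of the elements of $\Gamma$ lie on the unit circle.
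- Delsinne's theorem [De], applied to $(\alpha,2^{1/n})$, gives $h(\alpha)\gg(\log 3n)^{-\kappa}$ on $\mathbb Q(\mu,2^{1/n})^\times\setminus\langle2\rangle^{\rm div}$. This bound tends to $0$ as $n$ grows.

To our knowledge, the conjecture was not known for any group in which an element of infinite order has an $\ell$-th root for infinitely many primes $\ell$.

### New results

**Theorem A.** *Let $\alpha\neq0$ belong to the real field $\mathbb Q(2^{1/n}:n\ge1)$. Then either $\alpha=\pm2^q$ with $q\in\mathbb Q$, or*
$$h(\alpha)\ge\frac{\log2}{72}.$$
*The same holds with $2$ replaced by any squarefree integer $a>1$, with a positive lower bound independent of $a$.*

**Theorem B.** *Let $\Gamma$ have finite rank, and let $\Gamma_0\subset\Gamma$ be a finitely generated subgroup of the same rank. Suppose that, for all but finitely many primes $\ell$, the group $\Gamma/\Gamma_0$ contains no copy of $(\mathbb Z/\ell)^2$. Then Rémond's conjecture holds for $\Gamma$ and every number field $K$.*

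The hypothesis holds for every group of rank one with finite torsion. It also holds for $\mu\,\Gamma_0^{S\text{-div}}$ for every finite $S$. So Theorem B removes the unit condition from [CDPT, Corollary 0.7] and settles the two-prime case left open there.

The next theorem needs no hypothesis on $\Gamma$ beyond finite rank.

**Theorem C.** *Let $K$ be a number field, $\Gamma$ any group of finite rank, and $N\ge1$. There is $c>0$ such that $h(\alpha)\geq c$ for every $\alpha\notin\Gamma^{\rm div}\cup\{0\}$ of either of the following kinds:*

1. *$\alpha$ belongs to the ring $\mathcal O_K[1/N][\Gamma^{\rm div}]$;*
2. *$\alpha=x_1\gamma_1+\dots+x_N\gamma_N$ with $x_i\in K(\mu)$ and $\gamma_i\in\Gamma^{\rm div}$.*

Part 2 proves Plessis's conjecture in full, without its equidistribution hypothesis. For sums of radicals of integers, finite rank can be dropped too.

**Theorem D.** *Let $\alpha\ne0$ belong to the ring generated by all complex roots of all polynomials $X^n-a$ with $a\in\mathbb Z$, $n\ge1$. Then either $\alpha$ is itself such a root, or $h(\alpha)\ge(\log2)/72$.*

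We do not prove Rémond's conjecture in general. It remains open for the whole field $\mathbb Q(\mu,2^{1/n}:n\geq 1)$; see the remark at the end.

### Method

We use the approach of Chan, Pajaziti, Perissinotto and Perucca [CPPP] to the entanglement of radicals. They compare the degree of a radical extension with the index of the group of radicals, one prime at a time. They adjoin only the few roots of unity that Kneser's theorem requires, and control the remaining relations by Schinzel's theorem.

When degree and index agree, $\alpha$ has a unique expansion in radicals. The terms form a circulant matrix whose eigenvalues are conjugates of $\alpha$. Our main new step (§3) shows that, unless there is only one term, this matrix has two large nonzero minors on the same columns and on disjoint rows. The product formula then gives a height bound independent of the degree.

For an extension of $\ell$-power degree there is an error term at $\ell$. In §4 we bound it, in the main case by carrying the comparison of degree and index over to rings of integers. The finitely many remaining primes are treated in §5.

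Throughout, a *power* has a positive integer exponent. Absolute values extend the standard ones on $\mathbb Q$, and "above $\ell$" means at every place above $\ell$.

## 2. Entanglement

Let $F\subset\overline{\mathbb Q}$ be a field. A *radical over $F$* is a nonzero number with a power in $F$. A *radical group over $F$* is a group $F^\times\subset\Delta\subset\overline{\mathbb Q}^\times$ with $\Delta/F^\times$ finite. We write $\Delta_p$ and $\Delta_{p'}$ for the preimages in $\Delta$ of the $p$-part and the prime-to-$p$ part of $\Delta/F^\times$.

We always have $[F(\Delta):F]\le|\Delta/F^\times|$. We call $\Delta$ *unentangled* if equality holds. We use the following published results.

**Kneser [Kn].** *A radical group $\Delta$ is unentangled if every root of unity of odd prime order in $\Delta$ lies in $F$, and $i\in F$ whenever $1+i$ or $1-i$ lies in $\Delta$.*

**Schinzel [Sc, Theorem 2].** *If $a\in F^\times$ and $F(\zeta_n,a^{1/n})/F$ is abelian, then $a^m=b^n$ for some $b\in F^\times$ and some $m\mid n$ with $\zeta_m\in F$.*

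**Amoroso–Dvornicich [AD], Amoroso–Zannier [AZ2].** *If $K$ is a number field, every element of $K(\mu)^\times\setminus\mu$ has height at least a positive constant depending only on $[K:\mathbb Q]$. For $K=\mathbb Q$ one may take $(\log5)/12$.*

By Kneser's theorem, $\Delta$ is unentangled in each of these cases:

- **(K1)** $\mu\subset F$;
- **(K2)** $\Delta/F^\times$ is a $p$-group and $\mu_{2p}\subset F$;
- **(K3)** $\Delta/F^\times$ is a $p$-group, $p$ is odd, and $\zeta_p\notin\Delta$;
- **(K4)** $\Delta\subset\mathbb R$.

**Lemma 2.1.** *(a) If $\alpha\in F(\Delta)$ is a radical over $F$ and $\langle\Delta,\alpha\rangle$ is unentangled, then $\alpha\in\Delta$.*

*(b) In case (K2), every field $F\subset L\subset F(\Delta)$ equals $F(\Delta\cap L)$.*

*Proof.* (a) We have $|\langle\Delta,\alpha\rangle/F^\times|=[F(\Delta):F]\le|\Delta/F^\times|$.

(b) By (K2) over $L$, we have $[F(\Delta):L]=|\Delta/(\Delta\cap L)|$. The subfield $F(\Delta\cap L)$ has the same intersection with $\Delta$, so the same formula gives the same degree over it. ∎

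**Lemma 2.2.** *Let $\Delta$ be a radical group over a number field $K$, and let $K'$ be generated over $K$ by a subset of $\Delta$. Suppose that $h\ge c_0$ on $K'(\mu)^\times\setminus\mu$. Let $\alpha\in K(\Delta)^\times$ satisfy $h(\alpha)<c_0/2$. If for every prime $p$ some power of $\alpha$ lies in $K'(\mu,\Delta_{p'})$, then $\alpha$ is a radical over $K$.*

*Proof.* The group $\mathrm{Gal}(K(\mu,\Delta)/K'(\mu))$ embeds in $\mathrm{Hom}(\Delta/K^\times,\mu)$. Its Sylow $p$-subgroup fixes $\Delta_{p'}$, and hence fixes a power of $\alpha$. So the whole group fixes a power of $\alpha$. By Lemma 2.1(a) and (K1), $\alpha=\delta\beta$ with $\delta\in\Delta$ and $\beta\in K'(\mu)$.

The extension $K'(\mu)/K$ is Galois. For $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/K)$, the element $\sigma\beta/\beta\in K'(\mu)$ has height $h(\sigma\alpha/\alpha)\le2h(\alpha)<c_0$. So it is a root of unity. Taking the norm from $K(\beta)$ to $K$ shows that $\beta$ is a radical over $K$. ∎

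The next lemma also follows from a result of Rémond; see [Pl2, §1.2].

**Lemma 2.3.** *Let $K$ be a number field and $\Gamma_0\subset K^\times$ a finitely generated group. The height has a positive lower bound on the radicals over $K$ that lie in $K(\Gamma_0^{\rm div})\setminus\Gamma_0^{\rm div}$.*

*Proof.* Let $\alpha$ be such a radical. By Lemma 2.1(a) over $K(\mu)$, we have $\alpha\in\beta\,\Gamma_0^{\rm div}$, where $\beta\in K(\mu)$ is a radical over $K$. Let $w$ be the number of roots of unity in $K$. Schinzel's theorem gives $\beta^w\in\mu K^\times$. Thus $\alpha^w\in b\,\Gamma_0^{\rm div}$ with $b\in K^\times\setminus\Gamma_0^{\rm div}$.

For $x\in K^\times$ put $\mathrm{Log}\,x=\big(\tfrac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}\log|x|_v\big)_v$, so that $\|\mathrm{Log}\,x\|_1=2h(x)$. Let $V$ be the real span of $\mathrm{Log}\,\Gamma_0$. Then $2w\,h(\alpha)\ge\mathrm{dist}(\mathrm{Log}\,b,V)$.

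Choose a finite set $T$ of places, containing the infinite ones, such that $\Gamma_0$ consists of $T$-units. If $b$ is not a $T$-unit, the distance is at least $(\log2)/[K:\mathbb Q]$.

Otherwise $\mathrm{Log}\,b$ lies in the lattice of logarithms of $T$-units. The space $V$ is spanned by vectors of this lattice, so the image of the lattice modulo $V$ is discrete. Also $\mathrm{Log}\,b\notin V$, because $b\notin\Gamma_0^{\rm div}$. So the distance again has a positive lower bound independent of $b$. ∎

## 3. A height inequality independent of the degree

Let $A$ be a finite abelian group of order $n$, written additively. Let $(e_j)_{j\in A}$ be the standard basis of $\overline{\mathbb Q}^A$, and let $T_s$ be the translation $e_j\mapsto e_{j+s}$. Let $V_J$ be the span of the $e_j$ with $j\in J$. For a matrix $M$, let $M_{I,J}$ be the submatrix with rows $I$ and columns $J$.

**Lemma 3.1.** *Let $M$ be an invertible matrix commuting with all $T_s$. Suppose that $\operatorname{rank}(M-cT_s)\ge\rho$ for all $c\in\overline{\mathbb Q}$ and $s\in A$. Then there are sets $I,I',J\subset A$ of the same size $k\ge\rho/18$ such that*
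$$I\cap I'=\emptyset,\qquad\det M_{I,J}\ne0,\qquad\det M_{I',J}\ne0 .$$

*Proof.* Choose $I,I',J$ with the three displayed properties and with $k\ge0$ maximal. Put $U=MV_J+V_I+V_{I'}$ and $r=\dim U\le3k$.

*Step 1: modulo $U$, each column of $M$ has at most one nonzero entry.* Let $j\notin J$. There are vectors $u,u'\in Me_j+MV_J$ such that $u$ vanishes on $I$ and $u'$ vanishes on $I'$. For $i\notin I$, column operations give
$$\det M_{I\cup\{i\},J\cup\{j\}}=\pm u_i\det M_{I,J},$$
and likewise for $u'$ and $I'$.

Suppose that both $u$ and $u'$ had at least two nonzero coordinates outside $I\cup I'$. We could then choose $i\neq i'$ outside $I\cup I'$ with $u_iu'_{i'}\ne0$, contradicting the maximality of $k$. Hence
$$Me_j\equiv c_je_{j+s_j}\pmod U$$
for some $c_j\in\overline{\mathbb Q}$ and $s_j\in A$. This also holds for $j\in J$, with $c_j=0$. Fix such a pair $t_j=(c_j,s_j)$ for each $j$, and define $M_0$ by $M_0e_j=c_je_{j+s_j}$. The image of $M-M_0$ lies in $U$.

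*Step 2: the function $j\mapsto t_j$ is far from constant.* If $t_j=(c,s)$ for all $j$ in a set $B$, then $(M-cT_s)V_B\subset U$. Hence $\rho\le r+n-|B|$. So for each $j$ there are at least $\rho-r$ elements $a\in A$ with $t_{j-a}\ne t_j$. By averaging, there is $a\in A$ for which the set
$$Y=\{j:t_{j-a}\ne t_j\}$$
has at least $\rho-r$ elements.

*Step 3: translation invariance.* Since $M$ commutes with $T_a$, the matrix $W=M_0-T_aM_0T_{-a}$ has rank at most $2r$. Its columns
$$We_j=c_je_{j+s_j}-c_{j-a}e_{j+s_{j-a}}$$
have at most two nonzero entries. Its image is spanned by at most $2r$ columns, so it lies in $V_Z$ for a set $Z$ with $|Z|\le4r$.

If $j\in Y$ and $c_j\ne0$, the coefficient of $e_{j+s_j}$ in $We_j$ is nonzero, so $j+s_j\in Z$. Therefore $M_0V_Y\subset V_Z$, and $MV_Y\subset V_Z+U$. Since $M$ is invertible, $|Y|\le5r$. Thus $\rho\le6r\le18k$. ∎

For the rest of this section and in Lemma 4.1, let $F$ be a number field and $\Delta$ an unentangled radical group over $F$. We assume that the order $n$ of $A=\Delta/F^\times$ is a power of a prime $\ell$, possibly $1$.

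Choose representatives $\delta_j$ for $j\in A$. Then $E=F(\Delta)$ is the graded algebra $\bigoplus_jF\delta_j$. Write $\alpha\in E^\times$ as
$$\alpha=\sum_{j\in A}\alpha_j,\qquad\alpha_j\in F\delta_j,$$
and call the $\alpha_j$ its *components*. As $\chi$ runs over the characters of $A$, the maps
$$\alpha\mapsto\alpha^\chi=\sum_j\chi(j)\alpha_j$$
are the $n$ embeddings of $E$ in $\overline{\mathbb Q}$ over $F$. Put
$$M(\alpha)=\sum_s\alpha_sT_s=(\alpha_{i-j})_{i,j\in A}.$$

Call a pair $(C,\eta)$ with $C\ge1$ and $\eta\ge0$ *admissible for $\alpha$* if
$$\log|D|\le n\eta+C\sum_\chi\log^+|\alpha^\chi| \tag{1}$$
for every minor $D$ of $M(\alpha)$ and every $\ell$-adic absolute value on $\overline{\mathbb Q}$.

**Proposition 3.2.** *If $\alpha\in E^\times\setminus\Delta$ and $(C,\eta)$ is admissible for $\alpha$, then*
$$C\,h(\alpha)+\eta\ \ge\ \frac{\log2}{36}\Big(1-\frac1\ell\Big).$$

*Proof.* Put $M=M(\alpha)$. The vector $\sum_j\chi(j)^{-1}e_j$ is an eigenvector of $T_s$ with eigenvalue $\chi(s)$. Hence
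$$M=\Phi\,\mathrm{diag}(\alpha^\chi)\,\Phi^{-1},\qquad\Phi=(\chi(j)^{-1})_{j,\chi},\qquad\Phi^{-1}=\tfrac1n(\chi(j))_{\chi,j}. \tag{2}$$
In particular $M$ is invertible.

The eigenvalue $\alpha^\chi-c\chi(s)$ of $M-cT_s$ vanishes exactly when $(\alpha/\delta_s)^\chi=c/\delta_s$. Since $\alpha/\delta_s\notin F$, its degree over $F$ is at least $\ell$. So this happens for at most $n/\ell$ characters. Lemma 3.1 now gives invertible submatrices $P=M_{I,J}$ and $P'=M_{I',J}$ with $I\cap I'=\emptyset$, of size
$$k\ge\frac n{18}\Big(1-\frac1\ell\Big).$$

We estimate $z=\det P\det P'\ne0$ at each place $v$ of a number field containing $E$ and $\mu_n$. Put $H_v=\sum_\chi\log^+|\alpha^\chi|_v$.

*Finite places not above $\ell$.* The matrices $\Phi$ and $\Phi^{-1}$ are integral at $v$. By (2) and the Cauchy–Binet formula, $\log|z|_v\le2H_v$.

*Places above $\ell$.* By (1), $\log|z|_v\le2n\eta+2CH_v$.

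*Infinite places.* View the matrices as complex matrices, and let $G=M_{A,J}$. The matrix $n^{-1/2}\Phi$ is unitary, so the singular values of $M$ are the $|\alpha^\chi|_v$. Hence
$$\det(G^*G)\le\|{\textstyle\bigwedge^k}M\|^2\le e^{2H_v}.$$
Since $I$ and $I'$ are disjoint, $G^*G-P^*P-P'^*P'$ is positive semidefinite. If $\lambda_1,\dots,\lambda_k$ are the singular values of $P'P^{-1}$, it follows that
$$\det(G^*G)\ge|\det P|^2\prod_i(1+\lambda_i^2)\ge2^k|\det P|^2\prod_i\lambda_i=2^k|z|_v .$$
Thus $\log|z|_v\le2H_v-k\log2$.

Sum these estimates with the usual weights. Since $h(\alpha^\chi)=h(\alpha)$, the product formula gives
$$0\le2Cn\,h(\alpha)+2n\eta-k\log2 .\qquad∎$$

## 4. The error term at $\ell$

**Lemma 4.1.** *(a) If $\alpha$ is a sum of elements of $\Delta$ that are integral above $\ell$, then $(1,0)$ is admissible.*

*(b) If $\alpha$ has at most $N$ nonzero components, then $\big(2^N,\frac{N\log\ell}{\ell-1}\big)$ is admissible.*

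*(c) If $\Delta=F^\times\langle\theta\rangle$ and $\theta^n$ has order prime to $\ell$ at every prime of $F$ above $\ell$, then $(1,0)$ is admissible.*

*Proof.* Fix an $\ell$-adic absolute value and a component $\alpha_{j_0}$ of largest absolute value. Every minor satisfies $\log|D|\le n\log^+|\alpha_{j_0}|$.

(a) Each component is a sum of some of the given elements, so $|\alpha_{j_0}|\le1$.

(b) For each $j\ne j_0$ with $\alpha_j\ne0$, choose a character $\chi_j$ with $\chi_j(j)\ne\chi_j(j_0)$. Apply the operators
$$f(\chi)\longmapsto f(\chi\chi_j)-\chi_j(j)f(\chi)$$
successively to the function $f(\chi)=\alpha^\chi$. The result is
$$\chi(j_0)\,\alpha_{j_0}\prod_j\big(\chi_j(j_0)-\chi_j(j)\big).$$
Distinct roots of unity are at distance at least $\ell^{-1/(\ell-1)}$. So there is a set $\Psi$ of at most $2^N$ characters such that, for every $\chi$,
$$\log^+|\alpha_{j_0}|\le\frac{N\log\ell}{\ell-1}+\sum_{\psi\in\Psi}\log^+|\alpha^{\chi\psi}| .$$
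Summing over $\chi$ gives (1).

(c) The nonzero components have distinct absolute values. Hence $|\alpha^\chi|=|\alpha_{j_0}|$ for every $\chi$. ∎

In the next lemma it is essential to adjoin $\zeta_\ell$ only when Kneser's theorem requires it.

**Lemma 4.2.** *Let $\ell$ be an odd prime unramified in a number field $F_0$. Let $\theta$ be a unit above $\ell$ whose order modulo $F_0^\times$ is a power of $\ell$. Put $F=F_0(\zeta_\ell)$ if $\zeta_\ell\in F_0^\times\langle\theta\rangle$, and $F=F_0$ otherwise.*

*Then $\Delta=F^\times\langle\theta\rangle$ is unentangled, and $\big(1,\frac{\log\ell}{\ell-1}\big)$ is admissible for every $\alpha\in F(\theta)^\times$.*

*Let $n=|\Delta/F^\times|$. If $F=F_0$ and $\theta^n$ is not an $\ell$-th power in any completion of $F$ above $\ell$, then $(1,0)$ is admissible.*

*Proof.* The group is unentangled by (K2) or (K3). Put $a=\theta^n$. Fix an $\ell$-adic absolute value, let $F_v$ be the corresponding completion, and put $d_v=[F_v:\mathbb Q_\ell]$. Let $R=\mathcal O_{F_v}[X]/(X^n-a)$, and let $\widetilde R$ be the maximal order of $F_v[X]/(X^n-a)$.

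*Step 1: reduction to an index.* In the basis $1,\theta,\dots,\theta^{n-1}$, multiplication by $\alpha$ has matrix $(\alpha_{i-j}\theta^{j-i})$. Since $|\theta|=1$, its minors have the same absolute values as those of $M(\alpha)$. By the Smith normal form, every such minor satisfies
$$|D|^{d_v}\le[R+\alpha R:R]\le[\widetilde R+\alpha\widetilde R:\widetilde R]\,[\widetilde R:R].$$
As $\widetilde R$ is a product of rings of integers of local fields,
$$[\widetilde R+\alpha\widetilde R:\widetilde R]=\prod_\chi\max(1,|\alpha^\chi|)^{d_v}.$$
It therefore suffices to prove
$$[\widetilde R:R]\le\ell^{\,d_vn/(\ell-1)}, \tag{3}$$
and to prove $R=\widetilde R$ in the situation of the last assertion.

*Step 2: Eisenstein polynomials.* Let $\mathcal O$ be the ring of integers of the completion of $F_0$. Let $b\in\mathcal O^\times$, let $m=\ell^u$ with $u\geq 0$, and let $\zeta$ be a root of unity of $\ell$-power order. We claim that
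$$\mathcal O[\zeta][X]/(X^m-\zeta b)$$
is a discrete valuation ring if $m=1$, or $\zeta\ne1$, or $b$ is not an $\ell$-th power in $\mathcal O$.

For $m>1$, choose $x\in\mathcal O$ with $x^m\equiv b\pmod\ell$. The intermediate coefficients of $(X+x)^m-\zeta b$ are divisible by $\ell$. Its constant term is $(x^m-b)+(1-\zeta)b$.

If $\zeta\ne1$, this is a uniformizer of $\mathcal O[\zeta]$, because $\ell$ is odd. If $\zeta=1$ and $b$ is not an $\ell$-th power, it is again a uniformizer, because $1+\ell^2\mathcal O$ consists of $\ell$-th powers. So the polynomial is Eisenstein, which proves the claim.

*Step 3: the case $F\ne F_0$.* Let $\ell^s$ be the order of $\theta$ modulo $F_0^\times$. The class of $\zeta_\ell$ generates the subgroup of order $\ell$ in $F_0^\times\langle\theta\rangle/F_0^\times$. So $\theta^{\ell^{s-1}}=\zeta b$, with $\zeta$ of order $\ell$ and $b\in F_0$. By Step 2, $X^{\ell^{s-1}}-\zeta b$ is irreducible over $F$. Hence $n=\ell^{s-1}$, and Step 2 also gives $R=\widetilde R$.

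*Step 4: the case $F=F_0$.* Write $a=b^{\ell^t}$ with $b\in\mathcal O^\times$, $\ell^t\mid n$, and $t$ maximal. Put $m=n/\ell^t$ and
$$g_i=X^{m\ell^i}-b^{\ell^i},\qquad f_0=g_0,\qquad f_i=g_i/g_{i-1}\quad(1\le i\le t).$$
Then $X^n-a=f_0\cdots f_t$. We have $\mathcal O[X]/(f_i)\cong\mathcal O[\zeta][X]/(X^m-\zeta b)$ with $\zeta$ of order $\ell^i$. By Step 2, $\widetilde R=\prod_i\mathcal O[X]/(f_i)$.

For $i\ge1$, the polynomial $f_i$ is congruent modulo $g_{i-1}$ to $\ell$ times a unit. So the injection
$$\mathcal O[X]/(g_i)\longrightarrow\mathcal O[X]/(g_{i-1})\times\mathcal O[X]/(f_i)$$
has cokernel $\mathcal O[X]/(g_{i-1},\ell)$, of order $\ell^{\,d_vm\ell^{i-1}}$. Since $\sum_{i=1}^tm\ell^{i-1}\le n/(\ell-1)$, we obtain (3). If $a$ is not an $\ell$-th power in $F_v$, then $t=0$ and $R=\widetilde R$. ∎

## 5. A fixed prime

Fix a prime $p$, and normalize the valuation of $\overline{\mathbb Q}_p$ by $v(p)=1$. For finite extensions $\mathcal L/\mathcal K/\mathbb Q_p$, let $\mathfrak d(\mathcal L/\mathcal K)$ be the valuation of the different. Put $\mathfrak d(\mathcal L)=\mathfrak d(\mathcal L/\mathbb Q_p)$. We use the standard properties of the different [Se, Ch. III]. The two arguments in the next lemma are modelled on those of Fontaine in [Fo1] and [Fo2].

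**Lemma 5.1.** *(a) If $\theta_1/\theta_2$ is a root of unity of order $p^s$, $s\geq1$, then $\mathfrak d(\mathbb Q_p(\theta_i))\ge s-2$ for $i=1$ or $i=2$.*

*(b) If $\mathcal L/\mathcal K$ is generated by elements whose $m$-th powers lie in $\mathcal K^\times$, then $\mathfrak d(\mathcal L/\mathcal K)\le v(m)+2$.*

*Proof.* (a) Multiply both numbers by the same element of $p^{\mathbb Z}$, so that $0\le v(\theta_i)<1$. Put $\zeta=\theta_1/\theta_2$, $\mathcal L=\mathbb Q_p(\theta_1,\theta_2)$ and $\Omega=\Omega_{\mathcal O_{\mathcal L}/\mathbb Z_p}$.

The module of differentials of an extension of $p$-adic integer rings is cyclic, and its annihilator is the different. Consider the exact sequence
$$\mathcal O_{\mathcal L}\otimes\Omega_{\mathbb Z_p[\zeta]/\mathbb Z_p}\to\Omega\to\Omega_{\mathcal O_{\mathcal L}/\mathbb Z_p[\zeta]}\to0 .$$
Comparing lengths, by transitivity of the different, shows that the first map is injective. So the annihilator of $d\zeta\in\Omega$ has valuation $\mathfrak d(\mathbb Q_p(\zeta))=s-\frac1{p-1}$.

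Now $\theta_2\,d\zeta=d\theta_1-\zeta\,d\theta_2$, and the different of $\mathbb Q_p(\theta_i)$ kills $d\theta_i$. Hence $v(\theta_2)+\max_i\mathfrak d(\mathbb Q_p(\theta_i))\ge s-1$.

(b) We may assume that $\mathcal L/\mathcal K$ is totally ramified of degree $e>1$. Suppose that $\mathfrak d(\mathcal L/\mathcal K)>v(m)+2$. Let $\pi$ and $y$ be uniformizers of $\mathcal K$ and $\mathcal L$. Write the minimal polynomial of $y$ as $g=X^e-\pi U(X)$, with $U\in\mathcal O_{\mathcal K}[X]$ and $U(0)$ a unit.

Let $\sigma y\ne y$ be a conjugate nearest to $y$, and put
$$\mathcal B=\{z\in\overline{\mathbb Q}_p:v(z-y)\ge v(\sigma y-y)\}.$$
For $z\in\mathcal B$ and any root $y'\ne y$ of $g$, we have $v(z-y')\ge v(y-y')$. Therefore
$$v(g(z))\ge v(g'(y))>v(m)+2 .$$
Also $v(z)>0$, so $U(z)$ is a unit.

Let $\delta$ be one of the generators, scaled by $\mathcal K^\times$ so as to be integral. Write $\delta=y^iP(y)$ and $\delta^m=\pi^jb$, where $P\in\mathcal O_{\mathcal K}[X]$ and $P(y)$, $b$ are units. Then $im=ej$, and $g$ divides $U^jP^m-b$ in $\mathcal O_{\mathcal K}[X]$. For $z\in\mathcal B$, the polynomial $f(X)=X^iP(X)/\delta$ satisfies
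$$f(z)^m=\Big(1+\frac{g(z)}{\pi U(z)}\Big)^{j}\,\frac{U(z)^jP(z)^m}{b}.$$
Hence $v(f(z)^m-1)>v(m)+1$. Taking an $m$-th root by means of $\exp$ and $\log$, we find $\xi\in\mu_m$ with $v(f(z)-\xi)>1$.

The image $f(\mathcal B)$ of a disc under a polynomial is a disc or a point. It contains $f(y)=1$ and $f(\sigma y)=\sigma\delta/\delta\in\mu_m$. If $\sigma\delta\ne\delta$, it therefore contains $\{x:v(x-1)\ge1\}$. The residue field of $\overline{\mathbb Q}_p$ is infinite, so this set is not covered by finitely many sets $\{x:v(x-\xi)>1\}$.

Thus $\sigma$ fixes every generator, contradicting $\sigma y\ne y$. ∎

The next lemma is the usual ramification argument of [AD], [ADZ] and [Am].

**Lemma 5.2.** *Let $E/E'$ be an extension of number fields of degree at most $Q$. For an embedding $\iota:E\to\overline{\mathbb Q}_p$, let $E_\iota$ and $E'_\iota$ be the closures of the images. Suppose that $\mathfrak d(E_\iota/E'_\iota)\ge2$ for at least half of the embeddings.*

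*Then there is an $E'$-embedding $\sigma:E\to\overline{\mathbb Q}$, other than the inclusion, such that for all $\beta\in E^\times$*
$$\sigma\beta/\beta\in\mu_{p^\infty}\qquad\text{or}\qquad h(\sigma\beta/\beta)\ge p^{-4Q^2}\log2 .$$

*Proof.* Take $\iota$ with $\mathfrak d(E_\iota/E'_\iota)\ge2$. Let $y$ be a uniformizer of $E_\iota$. Let $\tau$ run over the $e\le Q$ embeddings of $E_\iota$ over the maximal unramified subextension $\mathcal K$ of $E_\iota/E'_\iota$. Then
$$2\le(e-1)v(y)+\sum_{\tau\ne1}v(\tau y/y-1),\qquad(e-1)v(y)<1 .$$
So $v(\tau y/y-1)\ge1/Q$ for some $\tau\ne1$. Every $x\in E_\iota^\times$ has the form $y^iP(y)$, with $P\in\mathcal O_{\mathcal K}[X]$ and $P(y)$ a unit. Hence $v(\tau x/x-1)\ge1/Q$ for all such $x$.

Now let $\iota$ run over the embeddings of a Galois closure of $E/\mathbb Q$. For at least half of them we have found such a $\tau$. On $E$ we have $\tau\iota=\iota\sigma$ for an $E'$-embedding $\sigma$ other than the inclusion. One $\sigma$ occurs for a proportion at least $1/(2Q)$ of all $\iota$.

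Put $x=\sigma\beta/\beta$ and $q=p^{4Q^2}$. If $v(z-1)\ge1/Q$, then
$$v(z^p-1)\ge\min\{p\,v(z-1),\,v(z-1)+1\}\ge v(z-1)+1/Q .$$
So $v(\iota(x^q-1))\ge4Q$ for a proportion at least $1/(2Q)$ of the $\iota$. If $x^q\ne1$, we obtain
$$2\log p\le h(x^q-1)\le q\,h(x)+\log2 .\qquad∎$$

**Proposition 5.3.** *Given $p,d,r$, there are $c>0$ and $B$ with the following property. Let $K$ be a number field of degree at most $d$. Let $\Delta$ be a radical group over $K$ with $\Delta/K^\times$ generated by $r$ elements. If $\alpha\in K(\Delta)^\times$ and $h(\alpha)<c$, then a power of $\alpha$ lies in $K(\mu,\Delta_{p'},\Theta)$ for some subset $\Theta\subset\Delta$ with $[K(\Theta):K]\le B$.*

*Proof.* We may replace $K$ by $K(\mu_{2p})$ and $\Delta$ by $K(\mu_{2p})^\times\Delta$. So assume that $\mu_{2p}\subset K$. Put $F=K(\Delta_{p'})$.

Choose a minimal group $K^\times\subset\Theta\subset\Delta_p$ such that
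$$\beta=\alpha/\delta\in E:=F(\Theta)\quad\text{for some }\delta\in\Delta_p .$$
Let $p^s$ be the exponent of $\Theta/K^\times$. A power of $\alpha$ lies in $E$, and $[K(\Theta):K]\le p^{rs}$. So it suffices to bound $s$.

There is an integer $d_0$, depending only on $p$ and $d$, that bounds $\mathfrak d$ for all $p$-adic completions of $K$. Put
$$t=d_0+6,\qquad Q=p^{rt},\qquad c=\tfrac12p^{-4Q^2}\log2 .$$
Suppose that $s\ge t$. Let $E'=F(\Theta^{p^t})$, so that $[E:E']\le Q$. Lemma 5.1(b), applied over $K_\iota$, gives
$$\mathfrak d(E'_\iota)\le d_0+(s-t)+2=s-4\quad\text{for every }\iota .$$

Choose $\theta\in\Theta$ of order $p^s$ modulo $K^\times$. By (K2), $X^{p^s}-\theta^{p^s}$ is irreducible over $K$. So, as $\iota$ runs over the extensions to $E$ of a given embedding of $K$, the number $\iota\theta$ runs equally often over all roots of the image of this polynomial. By Lemma 5.1(a), the roots $\theta'$ with $\mathfrak d(\mathbb Q_p(\theta'))<s-2$ lie in one coset of $\mu_{p^{s-1}}$. Hence $\mathfrak d(E_\iota)\ge s-2$ for at least half of the $\iota$.

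Lemma 5.2 therefore applies. Take the embedding $\sigma$ it provides, and extend it to $\overline{\mathbb Q}$. Since $\sigma\delta/\delta\in\mu$, we have $h(\sigma\beta/\beta)\le2h(\alpha)<2c$. So $\sigma\beta/\beta\in\mu_{p^\infty}$. Thus $\beta^{p^u}$ lies, for some $u$, in the field
$$L=\{x\in E:\sigma x=x\},\qquad F\subset L\subsetneq E .$$
By Lemma 2.1(a) and (K2) over $L$, we have $\beta\in L^\times\Theta$. By Lemma 2.1(b), $L=F(\Theta\cap L)$. Since $\Theta\cap L\ne\Theta$, this contradicts the minimality of $\Theta$. Hence $s<t$. ∎

## 6. A uniform theorem

**Theorem 6.1.** *Let $d,r,N\ge1$, and let $S$ be a finite set of primes. There is $c=c(d,r,N,S)>0$ with the following property.*

*Let $K$ be a number field of degree at most $d$, and let $\Lambda$ be a group generated by $r$ radicals over $K$. Put $\Delta=K^\times\Lambda$, and let $\alpha\in K(\Delta)^\times$. Suppose that each prime $\ell\notin S$ satisfies at least one of these conditions:*

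- *(a) $\alpha$ is a sum of elements of $\Delta$ that are integral above $\ell$;*
- *(b) $\alpha$ is a sum of at most $N$ elements of $K(\mu)^\times\Lambda$;*
- *(c) $\Delta_\ell=K^\times\langle\theta\rangle$, where $\theta^{\ell^s}\in K$ has order prime to $\ell$ at every prime of $K$ above $\ell$, for some $s\ge0$;*
- *(d) $\Delta_\ell/K^\times$ is cyclic, $\ell$ is unramified in $K$, and $\Lambda$ consists of units above $\ell$.*

*If $h(\alpha)<c$, then $\alpha$ is a radical over $K$.*

*Proof.* Enlarge $S$ so that every $\ell\notin S$ is odd and satisfies $N\log\ell/(\ell-1)\le1/200$. Take $c\le2^{-N}/200$.

Let $\ell\notin S$, and put $F_0=K(\Delta_{\ell'})$. We choose a number field $F_0\subset F\subset F_0(\mu)$ over which $F^\times\Delta=F^\times\Delta_\ell$ is unentangled.

- In cases (a) and (b), adjoin $\mu_{2\ell}$ to $F_0$. In case (b), also adjoin enough roots of unity to contain the coefficients. Then (K2) and Lemma 4.1(a) or (b) apply.
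- In case (c), take $F=F_0$. It is generated over $K$ by roots of exponent prime to $\ell$, so $F/K$ is tamely ramified above $\ell$. Hence $\theta^{\ell^s}$ still has order prime to $\ell$ at the primes of $F$ above $\ell$. Thus $[F(\theta):F]=\ell^s$, and Lemma 4.1(c) applies.
- In case (d), $F_0$ is generated over $K$ by roots, of exponent prime to $\ell$, of units above $\ell$. So $\ell$ is unramified in $F_0$. Choose $\theta\in\Lambda$ generating $\Delta_\ell/K^\times$, and take $F$ as in Lemma 4.2.

In each case $(2^N,1/200)$ is admissible for $\alpha$. Moreover
$$2^Nh(\alpha)+\frac1{200}<\frac1{100}<\frac{\log2}{54}\le\frac{\log2}{36}\Big(1-\frac1\ell\Big).$$
By Proposition 3.2, $\alpha\in F^\times\Delta$. So a power of $\alpha$ lies in $K(\mu,\Delta_{\ell'})$.

For $p\in S$, decrease $c$ so that Proposition 5.3 applies, and let $\Theta_p$ be the set it gives. The field $K'=K(\Theta_p:p\in S)$ has degree bounded in terms of $d,r,N,S$. For every prime $p$, a power of $\alpha$ now lies in $K'(\mu,\Delta_{p'})$. The Amoroso–Zannier constant of $K'(\mu)$ depends only on $[K':\mathbb Q]$. After a last decrease of $c$, Lemma 2.2 completes the proof. ∎

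## 7. Proofs of the main theorems

**Proof of Theorems B and C.** Let $\Gamma_0\subset\Gamma$ be finitely generated of the same rank, so that $\Gamma_0^{\rm div}=\Gamma^{\rm div}$. Enlarge $K$ to contain $\Gamma_0$. Every finitely generated subgroup of $\Gamma^{\rm div}$ is generated by $r=\operatorname{rank}\Gamma+1$ elements. For Theorem B put $N=1$.

Let $S$ consist of the primes that divide $N$, the primes that ramify in $K$, and the primes above which some element of $\Gamma_0$ fails to be a unit. For Theorem B, add the finitely many exceptional primes of the hypothesis.

In Theorem B, we have $\alpha\in K(\Lambda)$ for a finitely generated $\Lambda\subset\Gamma$. The group $K^\times\Lambda/K^\times$ is a quotient of a finite subgroup of $\Gamma/\Gamma_0$. So condition (d) holds for all $\ell\notin S$.

In Theorem C, choose a finitely generated $\Lambda\subset\Gamma^{\rm div}$ containing the radicals and roots of unity needed to write $\alpha$. For all $\ell\notin S$, condition (a) holds in part 1 and condition (b) holds in part 2.

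In every case, Theorem 6.1 gives $c>0$, independent of $\alpha$, such that $h(\alpha)<c$ forces $\alpha$ to be a radical over $K$. Lemma 2.3 finishes the proof. ∎

**Proof of Theorem A.** Let $\alpha\in\mathbb Q(2^{1/m})^\times$ satisfy $h(\alpha)<(\log2)/72$. For a prime $\ell\mid m$, write $m=\ell^sm'$ with $\ell\nmid m'$. Put $F=\mathbb Q(2^{1/m'})$ and $\theta=2^{1/\ell^s}$. The group $F^\times\langle\theta\rangle$ is unentangled, of index $\ell^s$. We claim that it contains $\alpha$.

For $\ell=2$, this follows from Lemma 4.1(c) and Proposition 3.2.

Let $\ell$ be odd, so that $\ell$ is unramified in $F$. If $2$ is not an $\ell$-th power in any completion of $F$ above $\ell$, then $(1,0)$ is admissible by Lemma 4.2, and the claim follows in the same way.

Otherwise $2=b^\ell$ in such a completion. Then $b\equiv2\pmod\ell$, and so $2^\ell\equiv2\pmod{\ell^2}$. Thus $\ell$ is a Wieferich prime, and the least of these is $1093$. For $\ell\ge1093$,
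$$\frac{\log2}{36}\Big(1-\frac1\ell\Big)-\frac{\log\ell}{\ell-1}>0.012>\frac{\log2}{72}.$$
Lemma 4.2 and Proposition 3.2 again give the claim.

Write $\alpha=\sum_{0\le j<m}x_j2^{j/m}$ with $x_j\in\mathbb Q$. By the claim, the indices $j$ with $x_j\ne0$ are congruent modulo every prime power dividing $m$. So $\alpha=x\,2^{j/m}$ with $x\in\mathbb Q^\times$. If an odd prime occurred in $x$, we would have $h(\alpha)\ge\log3$. Hence $\alpha=\pm2^q$.

Now let $a>1$ be squarefree. Apply Theorem 6.1 with $K=\mathbb Q$, $\Lambda=\langle a^{1/m}\rangle$, $d=r=N=1$ and $S=\emptyset$. Condition (c) holds for $\ell\mid a$, and condition (d) holds for $\ell\nmid a$. So if $h(\alpha)$ is below an absolute constant, $\alpha$ is a radical over $\mathbb Q$. By Lemma 2.1(a) and (K4), $\alpha\in\mathbb Q^\times\Lambda$.

Thus $\alpha=\pm\prod_pp^{e_p}$, where $e_p\in\mathbb Z$ for $p\nmid a$, and the $e_p$ with $p\mid a$ are congruent modulo $\mathbb Z$. We have $h(\alpha)\ge|e_p|\log p$. If also $h(\alpha)<\frac12\log2$, then every $|e_p|$ is less than $\frac12$. So $e_p=0$ for $p\nmid a$, and the remaining exponents are equal. Hence $\alpha=\pm a^q$. ∎

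**Proof of Theorem D.** The number $\alpha$ is a finite sum of radicals over $\mathbb Q$ that are algebraic integers. Let $\Delta$ be the group generated by them and $\mathbb Q^\times$. Suppose that $h(\alpha)<(\log2)/72$.

For a prime $\ell$, put $F=\mathbb Q(\mu_{2\ell},\Delta_{\ell'})$. By (K2), Lemma 4.1(a) and Proposition 3.2, we have $\alpha\in F^\times\Delta$. So a power of $\alpha$ lies in $\mathbb Q(\mu,\Delta_{\ell'})$.

Apply Lemma 2.2 with $K=K'=\mathbb Q$ and $c_0=(\log5)/12$. It shows that a power of $\alpha$ is rational. This power is an algebraic integer, so it lies in $\mathbb Z$. ∎

**Remark.** For $\mathbb Q(\zeta_\ell,2^{1/\ell})$ over $\mathbb Q(\zeta_\ell)$, the order generated by the radicals is far from maximal at $\ell$. The argument of Lemma 4.2 then gives an error $\eta$ of size $\log\ell$ instead of $(\log\ell)/\ell$. This is why, for the full group $\Gamma^{\rm div}$, Theorem C restricts either the primes in the denominators or the number of terms.
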